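\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,lmodern}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\newcommand{\CC}{\mathcal{C}}
\newcommand{\Cr}{\operatorname{cr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title[Growth functions of groups]{Growth functions of groups below the Grigorchuk exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The first Grigorchuk group grows roughly like $\exp(n^{0.7674})$. It has been an open problem whether a finitely generated group of superpolynomial growth can have a smaller exponent.

We construct, for every $\alpha\in(3/4,1]$, a finitely generated residually finite group of growth $\exp(n^\alpha)$.

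More generally, we show that up to equivalence and an error factor $\exp(n^{3/4+o(1)})$, the growth functions of groups are exactly the non-decreasing log-concave functions. Log-concavity is a real restriction: it excludes arbitrarily rapid growth functions of algebras.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Growth of groups}
Let $G$ be a group with a finite generating set, and let $\gamma_G(n)$ be the number of elements in its ball of radius $n$. For non-decreasing functions, write $f\preceq g$ if there is a constant $C$ with $f(n)\leq g(Cn)$ for all large $n$, and write $f\sim g$ if $f\preceq g\preceq f$. The $\sim$-class of $\gamma_G$ does not depend on the generators.

Groups of polynomial growth are virtually nilpotent \cite{Gromov}. Grigorchuk \cite{Gri} discovered groups of \emph{intermediate} growth, that is, neither polynomial nor exponential. Bartholdi \cite{Bar} bounded the growth of the first of them by $\exp(n^{\alpha_0})$, where
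$$\alpha_0=\log 2/\log\eta_0=0.7674\ldots$$
and $\eta_0$ is the positive root of $X^3-X^2-2X-4$. Erschler and Zheng \cite{EZ} proved that this exponent is sharp. To our knowledge, no smaller exponent has been established for any group of intermediate growth.

\subsection{Which functions occur?}
The known realization theorems stop at the same exponent. Bartholdi and Erschler \cite{BE} realized every $f$ with $f(2n)\leq f(n)^2\leq f(\eta_0n)$, and in particular $\exp(n^\alpha)$ for $\alpha\in[\alpha_0,1]$. Groups of oscillating growth were constructed by Brieussel \cite{Bri} and by Kassabov and Pak \cite{KP}. Zheng \cite{Zheng} prescribed $\log\gamma_G$ up to multiplicative constants for oscillating functions above $n^{\alpha_0}$. The following two problems are recorded in \cite[\S1.4]{BE}.

\begin{ques}\label{q:slow}
Is there a group whose growth lies strictly between polynomial and $\exp(n^{\alpha_0})$?
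\end{ques}

\begin{ques}\label{q:which}
Which equivalence classes of functions are growth functions of groups?
\end{ques}

We answer Question \ref{q:slow} affirmatively, with a smaller exponent.

\begin{thm}\label{thm:slow}
For every $\alpha\in(3/4,1]$ there is a finitely generated residually finite group $G$ with $\gamma_G(n)\sim\exp(n^\alpha)$.
\end{thm}

Our approach follows Greenfeld's treatment of the analogue of Question \ref{q:which} for algebras \cite{Gre}, which builds on \cite{BZ,SB}. His idea is to study the increments of a growth function. He finds an inequality between increments that survives passing to an equivalent function, and he violates it with functions that alternate between exponential stretches of decreasing rate and long stalls. He complements this obstruction by a realization theorem with a small error factor.

For groups, the corresponding inequality turns out to force concavity. Call $f$ \emph{log-concave} if $f=2^L$ for a non-decreasing concave function $L\colon[0,\infty)\to[0,\infty)$. Such a function consists of exponential stretches of decreasing rate, and we realize these stretches one by one. From now on logarithms are to base $2$.

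\begin{thm}\label{thm:main}
\begin{enumerate}
\item For every finitely generated group $G$ there is a log-concave function $f$ with $\gamma_G(n)\leq f(n)\leq\gamma_G(3n)$ for all $n\geq1$.
\item For every log-concave function $f=2^L$ there are a finitely generated residually finite group $G$ and a constant $C$ such that, for every $\varepsilon>0$ and all large $n$,
$$L(n/C)-n^{3/4+\varepsilon}\leq\log\gamma_G(n)\leq L(Cn)+n^{3/4+\varepsilon}.$$
\end{enumerate}
\end{thm}

This settles Question \ref{q:which} for all functions that absorb the error term.

\begin{cor}\label{cor:char}
Let $f\colon\mathbb N\to\mathbb N$ be non-decreasing, and suppose that $f(n)\sim f(n)\exp(n^\alpha)$ for some $\alpha\in(3/4,1]$. Then $f$ is equivalent to the growth function of a finitely generated group if and only if it is equivalent to a log-concave function.
\end{cor}

Within this class, every increasing submultiplicative function is equivalent to the growth function of an algebra \cite[Theorem~C]{SB}. For groups there are holes.

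\begin{prop}\label{prop:holes}
Let $g$ be subexponential and let $0<\alpha<1$. There is a finitely generated algebra whose growth function $f$ satisfies $f\succeq g$ and $f(n)\sim f(n)\exp(n^\alpha)$, and is not equivalent to the growth function of any group.
\end{prop}

We do not claim that $3/4$ is optimal. In particular, Grigorchuk's conjecture that there is no intermediate growth below $\exp(\sqrt n)$ is not affected.

\subsection{Where the exponent comes from}
A word acting on a path moves all of its vertices at once, and only some of them get from one end to the other. The new ingredient of this paper is a path with about $M^3$ vertices on which \emph{every} word needs about $M$ letters per crossing (Proposition \ref{prop:chain}). We obtain it by joining $M^2$ independent random paths of length $M$ in series. It gives a wreath recursion of degree about $M^3$ that divides total length by about $M$, and $3/4=\log M^3/\log M^4$.

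Several earlier ideas enter the construction. Bounding growth by a contracting wreath recursion is Grigorchuk's method \cite{Gri}. Each of our random paths is essentially a finite Schreier graph of a spinal group \cite{BS}. Crossings of linear Schreier graphs were used to bound growth in \cite{Nek,BNZ}. Testing one word against a family of labelled paths or double covers is familiar from lower bounds for universal traversal sequences \cite{BRT,Tompa}. Attaching finite groups to the levels of a recursion in order to adjust the growth comes from \cite{KP}; see also \cite{Zheng}. Part (1) of Theorem \ref{thm:main} is a short consequence of Ruzsa's triangle inequality (see \cite{Tao}).

Section \ref{sec:setup} introduces the objects we use, and Section \ref{sec:chains} constructs the paths. Section \ref{sec:real} contains the realization theorem, and Section \ref{sec:holes} the obstruction.

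\section{The setting: words, groups and chains}\label{sec:setup}

\subsection{Marked groups}
Let $B$ be a finite elementary abelian $2$-group, and put
$$F(B)=\langle a\mid a^2\rangle*B,\qquad S=aB.$$
A \emph{word of length $n$ over $B$} is an expression $w=ab_1ab_2\cdots ab_n$ with $b_t\in B$, where $b_t=1$ is allowed. We have $a\in S$, $B\subseteq S^2$ and $S\cup S^{-1}\subseteq S^3$. Hence every $g\in F(B)$ is represented by a word, and we write $|g|$ for the least length of one.

A \emph{group marked by $B$} is a group $G$ with an epimorphism $F(B)\to G$. Let $\ell_G(n)$ be the logarithm of the cardinality of the image of $S^n$ in $G$. This function is non-decreasing. Since $1\in S^2$, every element of length at most $n$ lies in $S^n\cup S^{n-1}$. So, with respect to the generators $S\cup S^{-1}$,
\begin{equation}\label{eq:compare}
\ell_G(n)\leq\log\gamma_G(n)\leq\ell_G(3n)+1.
\end{equation}

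\subsubsection{Joins}
Let $G_1,\dots,G_q$ be marked by $B_1,\dots,B_q$. Their \emph{join} $G_1\vee\dots\vee G_q$ is the subgroup of $\prod G_i$ generated by $(a,\dots,a)$ and the image of $\prod B_i$. It is marked by $\prod B_i$. A word over $\prod B_i$ is just a tuple of words of equal length, so
\begin{equation}\label{eq:join}
\ell_{G_1\vee\dots\vee G_q}=\ell_{G_1}+\dots+\ell_{G_q}.
\end{equation}

\subsubsection{Finite lamplighters}
For an integer $R\geq1$, let $\Lambda_R\leq(\Z/2)\wr\Sym(\Z/R)$ be generated by the reflections $a\colon x\mapsto1-x$ and $\sigma\colon x\mapsto-x$, and by the lamp $\tau$ at $0$. The elements $\sigma$ and $\tau$ commute, so $\Lambda_R$ is marked by $(\Z/2)^2$. We have
\begin{equation}\label{eq:lamp}
\min(n,R)\leq\ell_{\Lambda_R}(n)\leq\min(2n,R)+\log(4n+1).
\end{equation}
For the lower bound, $a\sigma$ is an $R$-cycle, so words with $b_t\in\{\sigma,\sigma\tau\}$ set $\min(n,R)$ lamps freely. For the upper bound, use $|S^n|\leq4^n$ when $2n\leq R$, and $|\Lambda_R|\leq2R\cdot2^R$ otherwise.

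\subsection{Chains}
A \emph{chain of length $M\geq1$ over $B$} is a sequence $\CC=(\chi_1,\dots,\chi_{M-1})$ of non-trivial characters $B\to\{\pm1\}$. It defines a right action of $F(B)$ on $X=\{1,\dots,2M\}$:
\begin{itemize}
\item $a$ exchanges $2p-1$ and $2p$ for $1\leq p\leq M$;
\item $b\in B$ exchanges $2p$ and $2p+1$ whenever $\chi_p(b)=-1$, and fixes all other points.
\end{itemize}
For $0\leq p\leq M$ we call $\{2p,2p+1\}\cap X$ the \emph{wall} $p$.

Given a word $w$ of length $n$, place a \emph{particle} at each $x\in X$. At time $t\in\{0,\dots,n\}$ this particle is at the point $x\cdot ab_1\cdots ab_t$. At every time, each point carries exactly one particle. At each step a particle moves to an adjacent wall: to the right from an odd point, and to the left from an even one. If it arrives at an interior wall $p$ at time $t$, it keeps its direction when $\chi_p(b_t)=-1$ and turns back otherwise. It always turns back at the walls $0$ and $M$.

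\subsection{Crossings and resistance}
Let $p<q$. A \emph{crossing from $p$ to $q$} consists of a particle and a time interval $[s,t]$ such that the particle is at wall $p$ at time $s$, at wall $q$ at time $t$, and strictly between them at all intermediate times. Its \emph{duration} is $t-s$.

Different crossings from $p$ to $q$ by one particle occupy disjoint intervals. A crossing is determined by $s$, since the particle must then be at the point $2p+1$. Whether a crossing starts at $s$ depends only on $w$ and on the \emph{subchain} $(\chi_{p+1},\dots,\chi_{q-1})$.

Let $\Cr_\CC(w)$ be the number of crossings from $0$ to $M$. Each of them contains a crossing from $p$ to $q$, and different ones contain different ones. Therefore
\begin{equation}\label{eq:sub}
\Cr_\CC(w)\leq\Cr_{\CC'}(w)\quad\text{for every subchain $\CC'$ of $\CC$.}
\end{equation}
Cutting a word interrupts at most one crossing per particle, so
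\begin{equation}\label{eq:cut}
0\leq\Cr_\CC(ww')-\Cr_\CC(w)-\Cr_\CC(w')\leq2M.
\end{equation}

\begin{defn}
The \emph{resistance} $\rho(\CC)$ is the largest number $\rho$ such that $\Cr_\CC(w)\leq n/\rho$ for all $n$ and all words $w$ of length $n$.
\end{defn}

At most one crossing starts at each time, and a single particle can be steered across in $M$ steps. Thus $1\leq\rho(\CC)\leq M$.

\section{Chains of large resistance}\label{sec:chains}

\subsection{Random doubling}
Fix $j\geq1$ and $V=(\Z/2)^j$. For a chain $\CC$ of length $M$ over $V$ and a non-trivial character $\chi$, define a chain of length $2M$ by
$$\CC^\chi=(\chi_1,\dots,\chi_{M-1},\chi,\chi_{M-1},\dots,\chi_1).$$

\begin{lem}\label{lem:fold}
Let $\chi$ be a uniformly random non-trivial character of $V$. For every word $w$,
$$\E\,\Cr_{\CC^\chi}(w)\leq\frac{2^{j-1}}{2^j-1}\,\Cr_\CC(w).$$
\end{lem}

\begin{proof}
Fix a time $s$, and in each of the two chains follow the particle which is at wall $0$ at that time. The folding $p\mapsto\min(p,2M-p)$ takes the sequence of walls visited in $\CC^\chi$ to the sequence visited in $\CC$. Indeed, at the middle wall both passing and turning fold to turning.

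A crossing of $\CC^\chi$ can therefore start at $s$ only if the particle in $\CC$ returns to wall $0$, and visits wall $M$ before its first return time $t$. In that case a crossing of $\CC$ starts at $s$. Let $b$ be the product of the letters $b_u$ over the times $u\in(s,t)$ at which this particle is at wall $M$. The element $b$ does not depend on $\chi$.

The particle in $\CC^\chi$ changes halves exactly at those of these times for which $\chi(b_u)=-1$. So it is at wall $2M$ at time $t$ if and only if $\chi(b)=-1$. This event has probability $0$ or $2^{j-1}/(2^j-1)$. Now sum over $s$.
\end{proof}

Start from the chain of length $1$, which is crossed $n$ times by each word of length $n$, and double it $j$ times with independent characters. This gives a random chain $\mathcal R$ of length $M=2^j$. Since $(1-2^{-j})^j\geq1-j2^{-j}\geq1/2$, every word $w$ of length $n$ satisfies
\begin{equation}\label{eq:mean}
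\E\,\Cr_{\mathcal R}(w)\leq2n/M.
\end{equation}

\subsection{One chain for all words}
A word chosen with knowledge of $\mathcal R$ can do much better than \eqref{eq:mean}. We show that no word does so on average over $M^2$ independent copies.

\begin{prop}\label{prop:chain}
For every $j\geq1$ there is a chain of length $8^j$ over $(\Z/2)^j$ whose resistance is at least $2^j/(200j^2)$.
\end{prop}

\begin{proof}
Let $M=2^j$, and let $\mathcal R_1,\dots,\mathcal R_{M^2}$ be independent copies of $\mathcal R$. Let $T\in\{1,2,4,\dots,M^2\}$, and let $v$ be a word of length $2T$. Denote by $Y_i(v)$ the number of crossings of $\mathcal R_i$ under $v$ which start in $[0,T)$ and have duration in $(T/2,T]$.

Each of the $2M$ particles makes at most two such crossings, so $0\leq Y_i(v)\leq4M$. By \eqref{eq:mean}, $\E Y_i(v)\leq4T/M$. Using independence and the inequality $e^y\leq1+2y$ on $[0,1]$, we get
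$$\E\exp\Big(\frac1{4M}\sum_iY_i(v)\Big)\leq\Big(1+\frac{2T}{M^2}\Big)^{M^2}\leq e^{2T}.$$
By Markov's inequality, the bound
\begin{equation}\label{eq:window}
\sum_iY_i(v)\leq4(2j+3)MT
\end{equation}
fails with probability at most $e^{-(2j+1)T}$. There are $2^{2jT}$ words of length $2T$, and $\sum_Te^{-T}<1$. We can therefore fix the chains $\mathcal R_i$ so that \eqref{eq:window} holds for all these $T$ and all $v$.

Now let $w$ be any word, of length $n$. Crossings of duration in $(T/2,T]$ exist only if $T<2n$. Such a crossing starts in some interval $[qT,(q+1)T)$, and there are $\lceil n/T\rceil\leq3n/T$ possible values of $q$. Apply \eqref{eq:window} to the part of $w$ between the times $qT$ and $(q+2)T$, extending $w$ arbitrarily if necessary. It follows that all the $\mathcal R_i$ together have at most $12(2j+3)Mn$ crossings of duration in $(T/2,T]$.

There are $2j+1$ values of $T$. Moreover, each $\mathcal R_i$ has at most $2M\cdot n/M^2$ crossings of duration greater than $M^2$. Altogether,
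$$\sum_{i=1}^{M^2}\Cr_{\mathcal R_i}(w)\leq\big(12(2j+1)(2j+3)+2\big)Mn\leq200j^2Mn.$$

Let $\CC$ be the concatenation of the $\mathcal R_i$, with an arbitrary non-trivial character between consecutive ones. Its length is $M^3$. By \eqref{eq:sub}, $\Cr_\CC(w)$ is at most the average of the numbers $\Cr_{\mathcal R_i}(w)$, which is at most $200j^2n/M$.
\end{proof}

\subsection{Prescribing the resistance}

\begin{cor}\label{cor:chain}
For every real $t\geq1$ there is a chain $\CC$ with $t\leq\rho(\CC)\leq t+2$, of length $O(t^3\log^6(2t))$, over a group of rank $O(\log(2t))$.
\end{cor}

\begin{proof}
We first show that appending one character $\chi$ to a chain $\CC$ of length $M$ increases the resistance by at most $2$. Choose $b$ with $\chi(b)=-1$, and let $w$ be a word of length $n$ with $c=\Cr_\CC(w)>0$. In the longer chain, $w$ has $c$ crossings from $0$ to $M$. At the end time $u$ of each, replace $ab_u$ by $(ab)(a1)(a\,bb_u)$. This is the same element of the free product, so positions at the original times do not change. The particle which has just crossed now visits wall $M+1$. The new word has length at most $n+2c$ and at least $c$ crossings of the longer chain, as required.

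Take the least $j$ with $2^j/(200j^2)\geq t$, so that $2^j=O(t\log^2(2t))$. The initial subchains of the chain from Proposition \ref{prop:chain} begin with resistance $1$ and end with resistance at least $t$. The first of them with resistance at least $t$ has the required properties.
\end{proof}

\section{Realizing log-concave functions}\label{sec:real}

\subsection{The wreath recursion of a chain}
An element $g$ of a wreath product $H\wr\Sym(X)$ consists of a permutation of $X$ and \emph{sections} $g_x\in H$ for $x\in X$, with $(gh)_x=g_xh_{x\cdot g}$. Thus the section of a word at $x$ is the product of the sections collected by the particle starting at $x$.

Let $\CC=(\chi_1,\dots,\chi_{M-1})$ be a chain over $V$ with resistance $\rho$. Let $B'$ be an elementary abelian $2$-group with basis $e_0,\dots,e_{r-1}$, where $r\geq2$. Adjoin three new involutions to $V$:
$$B(\CC)=V\times\langle\beta\rangle\times\langle d\rangle\times\langle d'\rangle.$$
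This group does not depend on $B'$. Extend each $\chi_p$ trivially to the new factors, and let $\eta$ be the character which is $-1$ on $\beta$ and trivial on $V$, $d$ and $d'$. Consider the chain
$$(\underbrace{\eta,\dots,\eta}_{r-1},\chi_1,\dots,\chi_{M-1}).$$
It gives an action of $F(B(\CC))$ on $X=\{1,\dots,N\}$, where
$$N=2(M+r-1)\geq\max(4,\rho).$$
We call $N$ the \emph{degree}. The subchain between wall $r-1$ and the last wall is $\CC$, and in this subsection a crossing means a crossing of that subchain. Such crossings depend only on the $V$-components of the letters.

We assign sections to the generators as follows:
\begin{itemize}
\item $d$ has section $e_p$ at the points of wall $p$, for $0\leq p\leq r-1$;
\item $d'$ has section $a$ at the last point $N$;
\item all other sections of $d$ and $d'$, and all sections of $a$, $\beta$ and $V$, are trivial.
\end{itemize}
The elements $d$ and $d'$ fix $X$ pointwise. Their sections have order at most $2$, are constant on walls, and have disjoint supports. So the relations of $B(\CC)$ hold, and we obtain a homomorphism
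$$F(B(\CC))\longrightarrow F(B')\wr\Sym(X).$$
For a group $H$ marked by $B'$, let $W(\CC,H)$ be the image of $F(B(\CC))$ in $H\wr\Sym(X)$. It is marked by $B(\CC)$.

\begin{lem}\label{lem:upper}
Every $g\in F(B(\CC))$ satisfies $\sum_{x\in X}|g_x|\leq|g|/\rho+3N$.
\end{lem}

\begin{proof}
Take a shortest word for $g$, and let $c_x$ be the number of crossings made by the particle starting at $x$. This particle collects elements of $B'$ at the walls $0,\dots,r-1$, and letters $a$ at the last wall. Between a factor of the first kind and a later factor of the second kind it makes a crossing. After merging consecutive factors of the same kind, $g_x$ is a product of elements of $B'$ and at most $c_x+1$ letters $a$. Hence $|g_x|\leq c_x+3$. Finally, $\sum_xc_x\leq|g|/\rho$.
\end{proof}

The next lemma shows that this estimate is nearly attained, for arbitrary sections.

\begin{lem}\label{lem:lower}
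Let $m\geq N^{11}$, and let $(h_x)_{x\in X}$ be words of length $m$ over $B'$. There is $g\in F(B(\CC))$ with $|g|\leq(\rho+14r^2)Nm$ and $g_x\in h_xB'$ for all $x$. Consequently, if $H$ is marked by $B'$ and $n\geq(\rho+14r^2)Nm$, then
$$\ell_{W(\CC,H)}(n)\geq N\big(\ell_H(m)-r-1\big).$$
\end{lem}

\begin{proof}
\textbf{Step 1: making every particle cross $m$ times.} Put $T=N^4$. Let $w_0$ be a word of length $T$ over $V$ with the largest possible number $c_0$ of crossings. By \eqref{eq:cut}, a word of length $n$ has at most $\lceil n/T\rceil(c_0+N)$ crossings. Applying this to high powers of an arbitrary word, and using \eqref{eq:cut} again, gives $1/\rho\leq(c_0+N)/T$. Since $\rho\leq N$, we obtain $c_0\geq(1-1/N)T/\rho$.

A \emph{round} consists of a random word followed by $w_0$. The random word has length $N^3+1$ or $N^3+2$ with equal probability, and its letters $b_t$ are independent and uniform in $V\times\langle\beta\rangle$. A round has length at most $(1+2/N)T$.

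Under the random word, after its first step, the wall of a given particle performs the simple random walk on $\Z/N$, folded onto $\{0,\dots,N/2\}$. Its position within the wall is uniform. The walk on $\Z/N$ has eigenvalues $\cos(2\pi k/N)$, and the random choice of length cancels the contribution of the eigenvalue $-1$. So its final probabilities differ from $1/N$ by at most $\cos(2\pi/N)^{N^3}\leq N^{-2}$.

Wherever the particle starts the round, it therefore begins $w_0$ at each point of $X$ with probability at least $(1-1/N)/N$. The number of crossings it makes during $w_0$ lies in $[0,T]$ and has expectation at least
$$\Big(1-\frac1N\Big)\frac{c_0}N\geq\Big(1-\frac2N\Big)\frac T{\rho N}.$$
Perform $q$ independent rounds, where
$$q=\Big\lceil\frac{\rho Nm}{(1-3/N)T}\Big\rceil\geq N^8.$$
If the particle makes fewer than $m$ crossings, it falls short of the sum of its conditional expectations by at least $qT/(\rho N^2)\geq qT/N^3$. By Azuma's inequality this has probability at most $\exp(-q/(2N^6))<1/N$. So there is a word $w$ over $V\times\langle\beta\rangle$ under which every particle makes at least $m$ crossings. Its length is at most
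$$q\Big(1+\frac2N\Big)T\leq\frac{N+2}{N-3}\,\rho Nm+2T\leq(\rho+21)Nm.$$
All sections of $w$ are trivial. Designate $m$ crossings of each particle.

\textbf{Step 2: writing the sections.} The set $Z=\{1,\dots,2r\}$ is an orbit of $\langle a,\beta\rangle$, and it contains the walls $0,\dots,r-1$. For each $p\leq r-1$, choose a product $u_p$ of fewer than $2r$ letters $a,\beta$ which moves the point $2r-1$ to wall $p$. Then $u_pdu_p^{-1}$ has length at most $8r$, and its section at $2r-1$ is $e_p$. Multiplying such elements we obtain, for each $b\in B'$, an element $\omega(b)$ of length at most $8r^2$ such that:
\begin{itemize}
\item $\omega(b)$ fixes $X$ pointwise and has section $b$ at $2r-1$;
\item its other sections lie in $B'$, and they are trivial outside $Z$.
\end{itemize}

Insert an element $\omega(b)$ into $w$ at the start of each designated crossing, and insert $d'$ at its end. If both kinds of insertion occur at the same time, put $d'$ first. The insertions do not change the positions of the particles at the original times.

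At times strictly inside a crossing the particle is outside $Z$. Indeed, it is to the right of wall $r-1$, and from the point $2r$ it would return to that wall at the next step. So during a designated crossing a particle collects exactly its own $b$, followed by $a$. At all other times it collects only elements of $B'$.

Write $h_x=ab_1\cdots ab_m$ and put $b_0=1$. Choose the inserted elements in chronological order. At the start of the $i$-th designated crossing of the particle $x$, choose $b$ so that the product of everything it has collected since its previous letter $a$ (or since the beginning, if $i=1$) becomes $b_{i-1}$. The resulting element $g$ satisfies
$$g_x\in ab_1\cdots ab_{m-1}aB'=h_xB'.$$
Its length is at most $(\rho+21+8r^2+2)Nm\leq(\rho+14r^2)Nm$.

\textbf{Step 3: counting.} The words of length $m$ meet at least $2^{\ell_H(m)-r}$ left cosets of the image of $B'$ in $H$. So the elements $g$ just constructed have at least $2^{N(\ell_H(m)-r)}$ distinct images in $W(\CC,H)$. They all lie in $S^n\cup S^{n-1}$, whose image has at most $2^{\ell_{W(\CC,H)}(n)+1}$ elements.
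\end{proof}

\subsection{Constructing the group}
Let $L$ be as in Theorem \ref{thm:main}(2).

\subsubsection{Decomposing the function}
If the slope of $L$ is bounded away from $0$, a free group of rank $2$ has the required growth. Assume therefore that the slope tends to $0$. After changing $L$ on $[0,1]$ and rescaling the variable, we may assume that $L(0)=0$ and that all slopes are at most $1$.

For each $i\geq0$, replace the part of the graph with slope in $(2^{-i-1},2^{-i}]$ by a segment of slope $2^{-i}$ with the same rise. The new function lies between $L(x)$ and $L(2x)$, so it suffices to treat that function. Thus we assume
\begin{equation}\label{eq:L}
L(x)=\sum_{i\geq0}2^{-i-1}\min(x,z_i),\qquad0\leq z_0\leq z_1\leq\cdots,
\end{equation}
where $z_i<\infty$ is the point at which the segment of slope $2^{-i}$ ends.

\subsubsection{The parameters}
For $k\geq0$, use Corollary \ref{cor:chain} with $t=(k+2)^2$ to choose a chain $\CC_k$, of resistance $\rho_k$. Put
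$$P_k=\rho_0\cdots\rho_{k-1},\qquad I_k=\{i\geq0: P_k\leq2^i<P_{k+1}\},$$
with $P_0=1$. For $i\in I_k$, use the same corollary with $t=2^i/P_k$ to choose a chain $\CC_i'$, of resistance $\rho_i'$. Then
\begin{equation}\label{eq:rho}
2^i\leq P_k\rho_i'\leq3\cdot2^i.
\end{equation}
Let $B_k=B(\CC_k)\times\prod_{i\in I_k}B(\CC_i')$. Since $|I_k|=O(\log(k+2))$, the rank $r_k$ of $B_k$ is $O(\log^2(k+2))$. In particular,
\begin{equation}\label{eq:kappa}
\kappa=\prod_{k\geq0}\big(1+14r_{k+1}^2/\rho_k\big)^{-1}>0.
\end{equation}

Let $N_k$ be the degree of the recursion of $\CC_k$ with $B'=B_{k+1}$. Let $N_i'$ be the degree of the recursion of $\CC_i'$ with $B'=(\Z/2)^2$. Put
$$D_k=N_0\cdots N_{k-1},\qquad E_i=D_kN_i'\quad(i\in I_k).$$
We have $N_k=O(\rho_k^3\log^6\rho_k)$ and $\rho_k\to\infty$, so
\begin{equation}\label{eq:D}
D_k\leq P_k^{3+o(1)}.
\end{equation}
Finally, choose integers $R_i\geq1$ with
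\begin{equation}\label{eq:R}
|E_iR_i-2^{-i-1}z_i|\leq E_i.
\end{equation}

\subsubsection{The group}
We want groups $G_k$, marked by $B_k$, such that
\begin{equation}\label{eq:G}
G_k=W(\CC_k,G_{k+1})\vee\bigvee_{i\in I_k}W(\CC_i',\Lambda_{R_i})\qquad(k\geq0).
\end{equation}
For each $K$, take the trivial group at level $K$, and use \eqref{eq:G} to define finite groups at the levels $K-1,\dots,0$. Let $Q_k^K\leq F(B_k)$ be the kernels of their markings.

An element is trivial in $W(\CC,H)$ exactly when it fixes $X$ pointwise and all its sections are trivial in $H$. It is trivial in a join exactly when it is trivial in each factor. Hence $Q_k^K$ decreases with $K$, and the groups
$$G_k=F(B_k)\Big/\bigcap_{K\geq k}Q_k^K$$
satisfy \eqref{eq:G}. The group $G=G_0$ is finitely generated and residually finite.

\subsection{The growth of $G$: proof of Theorem \ref{thm:main}(2)}
Fix $0<\delta<1/8$. For large $n$ put $\Delta=n^{3/4+2\delta}$, define $K$ by
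$$P_K\leq n^{1/4-\delta}<P_{K+1},$$
and let $I=I_0\cup\dots\cup I_{K-1}$.

Both $K$ and $|I|$ are $O(\log n)$. So $\rho_k$, $r_k$, $N_k$ and $N_i'$ are bounded by a fixed power of $\log n$ for $k\leq K$ and $i\in I$. Together with \eqref{eq:D}, this gives
\begin{equation}\label{eq:small}
n/P_K\leq n^{3/4+\delta+o(1)},\qquad\sum_{k\leq K}D_k+\sum_{i\in I}E_i\leq n^{3/4-3\delta+o(1)}.
\end{equation}
The terms of \eqref{eq:L} with $i\notin I$ add up to at most $x/P_K$. By \eqref{eq:R} and \eqref{eq:small}, for each fixed $c>0$ we therefore have
\begin{equation}\label{eq:approx}
\sum_{i\in I}\min(c\,2^{-i}n,E_iR_i)=L(2cn)+O(\Delta).
\end{equation}

\begin{prop}\label{prop:up}
We have $\ell_G(n)\leq L(4n)+O(\Delta)$.
\end{prop}

\begin{proof}
Take $g\in F(B_0)$ with $|g|\leq n$, and expand it by \eqref{eq:G} down to level $K$. This gives $D_k$ sections in $F(B_k)$ for each $k\leq K$, and $E_i$ sections in $F((\Z/2)^2)$ for each $i\in I$.

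Projecting to a factor of a join does not increase length. By Lemma \ref{lem:upper} and induction, the sections at level $k$ have total length at most $n/P_k+6D_k$. By the same lemma and \eqref{eq:rho}, the sections belonging to $i$ have total length at most $2^{-i}n+6E_i$.

The image of $g$ in $G$ is determined by the following data.
\begin{itemize}
\item The permutations occurring in the expansion, and the lengths of all the sections. These take $O(\log n)$ bits per section, so $O(\Delta)$ bits in total by \eqref{eq:small}.
\item The sections at level $K$. Given their lengths, these take at most $r_K(n/P_K+6D_K)=O(\Delta)$ bits.
\item For each $i\in I$, the images in $\Lambda_{R_i}$ of its $E_i$ sections. Given their lengths, by \eqref{eq:lamp} these take at most $\min(2\cdot2^{-i}n,E_iR_i)+O(E_i\log n)$ bits.
\end{itemize}
Add these bounds and apply \eqref{eq:approx} with $c=2$.
\end{proof}

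\begin{prop}\label{prop:low}
There is $c>0$, independent of $\delta$, with $\ell_G(n)\geq L(2cn)-O(\Delta)$.
\end{prop}

\begin{proof}
Put $m_0=n$, and for $k<K$ and $i\in I_k$ put
$$m_{k+1}=\Big\lfloor\frac{m_k}{(\rho_k+14r_{k+1}^2)N_k}\Big\rfloor,\qquad m_i'=\Big\lfloor\frac{m_k}{(\rho_i'+56)N_i'}\Big\rfloor.$$
By \eqref{eq:kappa}, $m_k\geq\kappa n/(P_kD_k)-2$. By \eqref{eq:rho}, $P_k(\rho_i'+56)\leq59\cdot2^i$. Also, by \eqref{eq:small} and the choice of $K$, all the numbers $n/(P_kD_k)$ and $n/(2^iE_i)$ are at least $n^{4\delta-o(1)}$. Hence for large $n$ all $m_k$ and $m_i'$ exceed $n^\delta$, and
$$E_im_i'\geq c\,2^{-i}n,\qquad\text{where }c=\kappa/60.$$

The degrees are bounded by a power of $\log n$, so Lemma \ref{lem:lower} applies to each factor of \eqref{eq:G}. With \eqref{eq:join} and \eqref{eq:lamp} it gives
$$\ell_{G_k}(m_k)\geq N_k\big(\ell_{G_{k+1}}(m_{k+1})-r_{k+1}-1\big)+\sum_{i\in I_k}N_i'\big(\min(m_i',R_i)-3\big).$$
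Multiply by $D_k$ and sum over $k<K$. The terms $D_k\ell_{G_k}(m_k)$ telescope, and \eqref{eq:small} yields
$$\ell_G(n)\geq\sum_{i\in I}\min(c\,2^{-i}n,E_iR_i)-O(\Delta).$$
Now apply \eqref{eq:approx}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Combine Propositions \ref{prop:up} and \ref{prop:low} with \eqref{eq:compare}, taking $\delta<\varepsilon/2$.
\end{proof}

The error term disappears once a power is added to $L$.

\begin{cor}\label{cor:exact}
If $f$ is log-concave and $\alpha\in(3/4,1]$, then $f(n)\exp(n^\alpha)$ is equivalent to the growth function of a finitely generated residually finite group.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main}(2) to $L(x)=\log f(x)+x^\alpha$, with $\varepsilon<\alpha-3/4$. Since $L(2x)\geq L(x)+(2^\alpha-1)x^\alpha$, for large $n$ we get $L(n/(2C))\leq\log\gamma_G(n)\leq L(2Cn)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slow}]
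Take $f=1$ in Corollary \ref{cor:exact}.
\end{proof}

\section{Log-concavity and rapid holes}\label{sec:holes}

\subsection{An inequality between increments}

\begin{lem}\label{lem:ruzsa}
Let $\gamma$ be the growth function of a finitely generated group. For $m\geq n\geq1$,
$$\frac{\gamma(m+n)}{\gamma(m)}\leq\frac{\gamma(3n)}{\gamma(n)}.$$
\end{lem}

\begin{proof}
Finite subsets of a group satisfy Ruzsa's inequality $|Y||XZ|\leq|XY||Y^{-1}Z|$. To see this, fix one factorization $xz$ of each element of $XZ$; then $(y,xz)\mapsto(xy,y^{-1}z)$ is injective. Take for $X$, $Y$ and $Z$ the balls of radii $m-n$, $n$ and $2n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
For $n\geq1$ consider the non-decreasing affine function
$$A_n(x)=\log\gamma_G(n)+\frac xn\log\frac{\gamma_G(3n)}{\gamma_G(n)}.$$
We have $\log\gamma_G(m)\leq A_n(m)$ for all $m$. For $m\leq n$ this is clear, and for $m>n$ it follows from $\lceil m/n\rceil-1$ applications of Lemma \ref{lem:ruzsa}. The function $L=\inf_nA_n$ is non-negative, non-decreasing and concave on $[0,\infty)$, and
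$$\log\gamma_G(n)\leq L(n)\leq A_n(n)=\log\gamma_G(3n).$$
Take $f=2^L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:char}]
Necessity is Theorem \ref{thm:main}(1). Conversely, suppose that $f\sim f_0$ with $f_0$ log-concave. Then $f(n)\sim f(n)\exp(n^\alpha)\sim f_0(n)\exp(n^\alpha)$, and Corollary \ref{cor:exact} applies.
\end{proof}

\subsection{Constructing a hole: proof of Proposition \ref{prop:holes}}
As in \cite{Gre}, we let a function stall for a long time and then resume its growth.

\begin{proof}[Proof of Proposition \ref{prop:holes}]
Choose a non-negative, non-decreasing, concave function $H_0(x)=o(x)$ with $H_0\geq\log g$, and put $H(x)=H_0(x)+x^\alpha$. Let $\varepsilon_k=2^{-k^2}$. Choose $y_1,y_2,\ldots\geq1$ inductively so that
$$y_k\geq ky_{k-1}\quad(k\geq2),\qquad H(ky_k)\leq\varepsilon_ky_k/k.$$
Let $q_k(x)$ be the Lebesgue measure of the intersection of $[0,x]$ with
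$$J_k=[0,y_k]\cup[ky_k,(k+1)y_k].$$
Every interval of length $x$ meets $J_k$ in measure at most $q_k(x)$, so $q_k$ is subadditive. Hence $L=H+\sum_k\varepsilon_kq_k$ is subadditive, and $f(n)=(n+1)\lceil2^{L(n)}\rceil$ is increasing and submultiplicative, with $f\geq g$.

Since $L(2x)\geq L(x)+(2^\alpha-1)x^\alpha$, we have
$$2^{L(n)}\sim f(n)\sim n^3f(n)\sim f(n)\exp(n^\alpha).$$
By \cite[Theorem~C]{SB}, for every increasing submultiplicative $f$ there is a finitely generated algebra $A$ with $f(n)\preceq\gamma_A(n)\preceq n^3f(n)$. In our case $\gamma_A\sim f$.

Suppose that $f$ is also equivalent to the growth function of a group. By Theorem \ref{thm:main}(1), there are a non-decreasing concave function $\Phi$ and a constant $C\geq1$ with $L(x)\leq\Phi(Cx)$ and $\Phi(x)\leq L(Cx)$ for all large $x$. For large $k$, put $y=y_k$, $x=ky$ and $u=x/(2C)\geq Cy$. Then
$$L(y)\leq\Phi(u)\leq\Phi(2u)\leq L(x),\qquad\Phi(4C^2u)\geq L(2x)\geq L(x)+\varepsilon_ky.$$
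By concavity,
\begin{equation}\label{eq:hole}
\varepsilon_ky\leq\Phi(4C^2u)-\Phi(u)\leq4C^2\big(\Phi(2u)-\Phi(u)\big)\leq4C^2\big(L(x)-L(y)\big).
\end{equation}
However, $q_1,\dots,q_k$ are constant on $[y,x]$, so
$$L(x)-L(y)\leq H(x)+ky\sum_{l>k}\varepsilon_l=o(\varepsilon_ky).$$
This contradicts \eqref{eq:hole} for large $k$.
\end{proof}

\end{document}
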